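# Level statistics and eigenfunction entropy of Erdős–Rényi networks at fixed average degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Erdős–Rényi (ER) networks with weighted edges and Gaussian on-site disorder, as the size $N\to\infty$ at fixed average degree $\xi$. We prove that, at every energy that is delocalized on the limiting tree, the levels of the giant component converge to the bulk process of the Gaussian Orthogonal Ensemble (GOE). The remaining levels converge to an independent Poisson process. The disorder need not be weak, and for large fixed $\xi$ these energies carry all but a small fraction of the levels. The spacing distribution $P(s)$ at these energies therefore has a limit, which is of Berry–Robnik form and is never a Brody distribution. We also determine the leading order of the eigenfunction entropy there. The proof rests on a uniqueness theorem for the cavity equation at real energy.

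## I. INTRODUCTION

A network with few edges per vertex is represented by a sparse random matrix [1]. Mirlin and Fyodorov [2] predicted by supersymmetry that the extended states of such matrices obey GOE statistics even when the average degree stays bounded. In that regime nothing averages out at a single vertex, and a positive fraction of the vertices lies outside the giant component.

We consider the following model. Each pair among $N$ vertices is joined independently with probability $\alpha=\xi/N$. The symmetric matrix $A$ has entries
$$A_{ii}=v_i,\qquad A_{ij}=\begin{cases}w_{ij}&\text{if $i$ and $j$ are joined},\\0&\text{otherwise}.\end{cases}\tag{1}$$
The $v_i$ are standard Gaussians, the $w_{ij}$ are copies of a variable $w$, and all are independent. The choice $w\sim\mathcal N(0,1/2)$ gives the *fully random* network of Méndez-Bermúdez et al. [3]. The choice $w\equiv1$ gives their network with *diagonal disorder*.

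From simulations with $N\le4000$, Ref. [3] concluded that $\xi$ alone fixes $P(s)$, the normalized Shannon entropy and the normalized entropic localization length. It also found that Brody distributions fit $P(s)$ well.

Proofs of GOE statistics for ER graphs have so far required $\xi\to\infty$. They were obtained for polynomially growing $\xi$ [4,5] and then for $\xi\ge(\log N)^{2+\kappa}$ [6]. Most recently, Bourgade, Cipolloni, Henheik, Huang and Knowles [7] treated arbitrarily slow growth, after averaging over the energy. Fixed degree has been reached for random *regular* graphs, without disorder [8,9] and with sufficiently weak disorder [10]. At large fixed $\xi$, the unweighted limiting tree is known to have absolutely continuous spectrum [11].

Here we treat fixed $\xi$, at fixed energy, throughout the delocalized phase. Two elements of our strategy appear in Ref. [10]. One is a local law for the empirical distribution of Green functions. The other is the use of perturbations that preserve the ensemble to produce the Gaussian component required by Landon, Sosoe and Yau [12]. In Ref. [10] stability comes from closeness to the clean regular tree. We replace this by a uniqueness theorem with no small parameter (Lemma 2), and we need only a moment of order $1+a$ of the Green function.

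Sections II and III state the results. Section IV treats the cavity equation, Sect. V the Green function of the finite network, and Sect. VI the level statistics. Section VII concludes.

## II. ERDŐS–RÉNYI FULLY RANDOM NETWORKS

Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $A$, with normalized eigenfunctions $\Psi^m$. For $\xi>1$, let $\mathcal C$ be the largest component, taken to be empty in case of a tie. Let $\theta>0$ solve $1-\theta=e^{-\xi\theta}$. For $\xi\le1$ put $\mathcal C=\emptyset$ and $\theta=0$.

### A. Delocalized energies

Let $\mathbb H$ be the open upper half-plane and $\overline{\mathbb H}=\mathbb H\cup\mathbb R$. For $z\in\overline{\mathbb H}$ and a probability measure $\mu$ on $\overline{\mathbb H}$, let $T_z\mu$ be the law of
$$g=\frac1{v-z-\Sigma},\qquad \Sigma=\sum_{k=1}^{K}w_k^2g_k.\tag{2}$$
Here $K$ is Poisson with mean $\xi$, $g_k\sim\mu$, and all variables are independent.

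The equation $\mu=T_z\mu$ is the cavity equation [13] of the Poisson Galton–Watson tree. For $z\in\mathbb H$ it has exactly one solution $\mu_z$ (Lemma 2). We define the *delocalized energies* by the usual criterion that $\operatorname{Im}g$ does not vanish on the real axis:
$$\mathcal D=\Big\{E\in\mathbb R:\ \limsup_{\eta\downarrow0}\mu_{E+\mathrm i\eta}(h)>0\Big\},\qquad h(g)=\frac{\operatorname{Im}g}{1+|g|^2}.$$
We write $\mu(f)=\int f\,d\mu$.

**Theorem 1.** *(a) The set $\mathcal D$ is open, and it is empty for $\xi\le1$. For $E\in\mathcal D$, the map $T_E$ has exactly one fixed point $\mu_E$ not supported on $\mathbb R$, and $\mu_z\to\mu_E$ as $z\to E$. The function $\rho_{\rm g}(E)=\pi^{-1}\mu_E(\operatorname{Im}g)$ is positive and continuous on $\mathcal D$.*

*(b) Let $\Lambda=(\xi\,\mathbb Ew^2)^{1/2}$ and $0<\kappa<2$. For all sufficiently large $\xi$, the set $\mathcal D$ contains $[-(2-\kappa)\Lambda,(2-\kappa)\Lambda]$. As $\xi\to\infty$, $\Lambda\rho_{\rm g}(\Lambda x)\to\sqrt{4-x^2}/(2\pi)$ uniformly for $|x|\le2-\kappa$.*

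For large fixed $\xi$, the set $\mathcal D$ thus contains the central half of the spectrum, which is the window used for $P(s)$ in Ref. [3].

### B. Nearest-neighbor energy level spacing distribution

For a finite graph $\mathcal T$, let $\rho_{\mathcal T}$ be the mean eigenvalue density per vertex of the matrix (1) on $\mathcal T$. Taking $\mathcal T$ to be the Galton–Watson tree, put
$$\rho_{\rm f}(E)=\mathbb E\big[\rho_{\mathcal T}(E);\,|\mathcal T|<\infty\big]\ \ge\ e^{-\xi}\,\frac{e^{-E^2/2}}{\sqrt{2\pi}}.$$
The lower bound is the contribution of isolated vertices. Let $\Xi_{\rm g}$ and $\Xi_{\rm f}$ be the point processes of the numbers $N(\lambda_m-E)$ coming from $\mathcal C$ and from its complement.

**Theorem 2.** *Let $\xi>1$ and $E\in\mathcal D$ be fixed. As $N\to\infty$, the pair $(\Xi_{\rm g},\Xi_{\rm f})$ converges in distribution to a pair of independent processes. The first is the GOE bulk process with intensity $\rho_{\rm g}(E)$. The second is the Poisson process with intensity $\rho_{\rm f}(E)$.*

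*For $\xi\le1$ and every $E\in\mathbb R$, the process $\Xi_{\rm f}$, which then contains all the levels, converges to the Poisson process with intensity $\rho_{\rm f}(E)$.*

Put $\rho=\rho_{\rm g}+\rho_{\rm f}$ and $\nu=\rho_{\rm g}/\rho\in(0,1)$. The unfolded spacings are $s_m=N\rho(\lambda_m)(\lambda_{m+1}-\lambda_m)$. Let $\mathcal E(s)$ be the probability that the GOE bulk process of unit intensity has no point in $[0,s]$. The Berry–Robnik distribution [14] is
$$P_\nu(s)=\frac{d^2}{ds^2}\Big[e^{-(1-\nu)s}\,\mathcal E(\nu s)\Big].$$

**Corollary 3.** *For a compact interval $J\subset\mathcal D$ and $\phi\in C_c([0,\infty))$,*
$$\frac1N\,\mathbb E\sum_{\lambda_m\in J}\phi(s_m)\longrightarrow\int_J\rho(E)\int_0^\infty\phi(s)P_{\nu(E)}(s)\,ds\,dE.$$
*Moreover $P_\nu(0)=1-\nu^2$. At $E=0$ this equals $(1+o(1))\sqrt{2\pi}\,\Lambda e^{-\xi}$ as $\xi\to\infty$.*

The limiting $P(s)$ has $0<P(0)<1$. A Brody distribution has $P(0)=1$ for $\beta=0$ and $P(0)=0$ for $\beta>0$, so none is the exact limit.

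For the fully random network, the leading term of $P(0)$ is $\sqrt{\pi\xi}\,e^{-\xi}$. This is about $0.004$ at $\xi=7$, the value at which Ref. [3] placed the onset of the GOE regime.

### C. Entropic eigenfunction localization length

Let $S_m=-\sum_i(\Psi^m_i)^2\ln(\Psi^m_i)^2$. The entropic localization length of Ref. [3] is $\ell_N=2.07\,e^{\langle S\rangle}$, where the average runs over the ensemble and over all eigenfunctions.

**Theorem 4.** *Let $J\subset\mathcal D$ be a compact interval of positive length. The mean entropy of the eigenfunctions of $\mathcal C$ with energy in $J$ is $\ln N-O(1)$. For all eigenfunctions with energy in $J$,*
$$\frac1{\ln N}\,\frac{\mathbb E\sum_{\lambda_m\in J}S_m}{\mathbb E\,\#\{m:\lambda_m\in J\}}\longrightarrow\frac{\int_J\rho_{\rm g}}{\int_J\rho}.$$
*For every fixed $\xi$, one has $\ell_N/N\le CN^{-e^{-\xi}}$.*

The normalized entropy on such windows therefore has a limit fixed by $\xi$. The collapse of $\ell_N/N$ onto a nonzero curve, also reported in Ref. [3], cannot persist as $N\to\infty$. The eigenfunctions of the giant component alone do have an entropic length of order $N$.

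## III. OTHER ERDŐS–RÉNYI RANDOM NETWORKS

### A. Networks with diagonal disorder

All statements of Sect. II hold, and are proved below, for any weight distribution with
$$\mathbb Ew^2<\infty,\qquad \mathbb E|w|^{-c_0}<\infty\quad\text{for some }c_0>0.\tag{3}$$
This includes every nonzero constant $w$, which is the Anderson model on the ER graph with Gaussian disorder of any strength. The set $\mathcal D$ and the densities depend on the law of $w$.

### B. Standard networks

The proofs use the random diagonal, so they do not apply to the plain adjacency matrix studied in Ref. [7]. For that matrix at fixed $\xi$, repeated small subgraphs create degenerate levels, and Theorem 2 would need a different formulation.

## IV. THE CAVITY EQUATION

Constants $c,C>0$ may depend on $\xi$, on the law of $w$, on the energy and on test functions, but never on $N$. We write $\eta=\operatorname{Im}z$, and $G(z)$ for the resolvent of the matrix under discussion.

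### A. Standard estimates

For fixed $\Gamma\in\overline{\mathbb H}$ and $g=(v-\Gamma)^{-1}$, integration over $v$ gives
$$\mathbb P(|g|>x)\le 1/x,\qquad \mathbb E\operatorname{Im}g\le2,\qquad \mathbb E|g|^{1+a}\le C_a(\operatorname{Im}\Gamma)^{-a}\quad(a>0).\tag{4}$$
By the Schur complement formula, these bounds apply to $G_{ii}$ conditionally on everything except $v_i$.

We use the Ward identity $\sum_j|G_{ij}|^2=\operatorname{Im}G_{ii}/\eta$. We also use that, for holomorphic $F:\mathbb H\to\mathbb H$, the quantity $\eta\operatorname{Im}F$ is nondecreasing in $\eta$ and $\operatorname{Im}F/\eta$ is nonincreasing.

Add independent standard Gaussians to the diagonal of any fixed symmetric $n\times n$ matrix. By the Wegner–Minami estimates [15], the number $\mathcal N$ of eigenvalues in an interval $I$ satisfies
$$\mathbb E\big[\mathcal N(\mathcal N-1)\cdots(\mathcal N-k+1)\big]\le(Cn|I|)^k,\qquad k\ge1.\tag{5}$$
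Summing over dyadic intervals gives two consequences for $n\le N$:

- For $\eta\ge1/N$, $N^{-1}\operatorname{Im}\operatorname{tr}G$ is bounded in every $L^p$.
- For $\eta\ge N^{-1+\epsilon}$, it is at most $C$ outside an event of probability $O(N^{-p})$, for every $p$.

For $\xi>1$ we use the following facts [16, Ch. 4]. With probability $1-O(N^{-c})$, we have $||\mathcal C|-\theta N|\le N^{2/3}$ and all other components have $O(\log N)$ vertices. The probability that vertex 1 lies outside $\mathcal C$ in a component of size at least $k$ is at most $Ce^{-ck}+CN^{-c}$. Combining these with (5),
$$\mathbb P\big(1\notin\mathcal C,\ \text{its component has an eigenvalue in }[x-\varrho,x+\varrho]\big)\le C\varrho+CN^{-c}.\tag{6}$$

Let $\chi(g,g')=|g-g'|(1+|g|^2)^{-1/2}(1+|g'|^2)^{-1/2}$ be the chordal distance. It is invariant under $g\mapsto-1/g$ and is at most $\min(1,|g-g'|)$. The function $h$ is invariant under the same map and is 1-Lipschitz for $\chi$. Let $d$ be the Wasserstein distance associated with $\chi$; it metrizes weak convergence.

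The map $(z,\mu)\mapsto T_z\mu$ is continuous. By (4), it takes values in the compact convex set of measures with $\mu(|g|>x)\le1/x$ for all $x>0$. This gives the following principle.

**(K)** If $z_n\to z$ and $d(\mu_n,T_{z_n}\mu_n)\to0$, then a subsequence of $\mu_n$ converges to a fixed point of $T_z$.

### B. Mass near the real axis

**Lemma 1.** *Let $\xi>1$. There is $\epsilon_0>0$ with the following property. For $R<\infty$ and $\delta_0\in(0,1)$ there are $c,C>0$ such that, if $|z|\le R$, $0<\delta_1\le\delta_0$, and*
$$d(\mu,T_z\mu)\le\delta_1^2,\qquad \mu(h>\delta_0)\ge\theta-\epsilon_0,$$
*then $\mu(h>\delta_1)\ge\theta-C\delta_1^{\,c}$.*

*Proof.* Put $q=1-\theta$. Since $\xi q<1$, we can choose $\epsilon_0>0$ and $\kappa_0<1$ such that $q(e^{\xi x}-1)\le\kappa_0x$ on $[0,\epsilon_0]$.

In (2), select the child $*$ with the largest value $h_*$ of $h(g_k)$, breaking ties by independent uniform marks. Put $h_*=0$ if $K=0$. Then $\mathbb P(h_*\le x)=e^{-\xi\mu(h>x)}$. With $\zeta=z-v+\sum_{k\ne*}w_k^2g_k$, the Cauchy–Schwarz inequality gives
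$$h(g)=h(\zeta+w_*^2g_*)\ge\frac{w_*^2}{1+|\zeta|^2+w_*^4}\,h_*.$$

Given $h_*$ and its mark, the other children form a Poisson process restricted to lower values. Completing it to the full process only increases $\sum w_k^2|g_k|$. Hence $h(g)$ stochastically dominates $Bh_*$, where
$$B=\frac{w^2}{1+X^2+w^4}\le\frac12,\qquad X=R+|v|+\sum_{k=1}^Kw_k^2|g_k|,$$
and $B$ is independent of $h_*$.

For $1\le x\le1/\delta_1$, Eq. (4) gives
$$\mu(|g|>x)\le T_z\mu(|g|>x/2)+C\delta_1^2x\le C/x.$$
So $\mathbb P(X>Cx^2)\le C/x$ in this range. By (3), $\mathbb P(B<x)\le Cx^c$ for all $x\ge\delta_1$. We can therefore fix a small $\gamma>0$, independent of $\mu$ and $\delta_1$, such that $\gamma\le\min(c,1)$ and
$$\kappa_0\,\mathbb E[(2/B)^\gamma;\,B\ge\delta_1]\le\kappa_1<1.$$

For $\delta\in[\delta_1,\delta_0]$ put $\Delta(\delta)=(\theta-\mu(h>\delta))_+$, which is at most $\epsilon_0$. A Lipschitz cutoff gives
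$$\mu(h\le\delta)\le\delta+T_z\mu(h\le2\delta)\le\delta+\mathbb E\,e^{-\xi\mu(h>2\delta/B)}.$$
Subtracting $q=e^{-\xi\theta}$ yields
$$\Delta(\delta)\le\delta+\mathbb P(B<2\delta/\delta_0)+\kappa_0\,\mathbb E\big[\Delta(2\delta/B);\,2\delta/B\le\delta_0\big].$$
The finite number $\Delta_*=\sup_{[\delta_1,\delta_0]}\delta^{-\gamma}\Delta(\delta)$ thus satisfies $\Delta_*\le C+\kappa_1\Delta_*$. ∎

### C. Uniqueness

**Lemma 2.** *For $z\in\mathbb H$, the map $T_z$ has exactly one fixed point. For real $z$ it has at most one fixed point with $\mu(\mathbb H)>0$. Such a fixed point requires $\xi>1$, and it satisfies $\mu(\mathbb H)=\theta$ and $\int_{\mathbb H}|g|^{1+a}d\mu<\infty$ for some $a>0$.*

*Proof.* Existence for $z\in\mathbb H$ follows from the Schauder–Tychonoff theorem.

*Integrability.* Let $z$ be real and $\mu(\mathbb H)>0$. Equation (2) gives $1-\mu(\mathbb H)=e^{-\xi\mu(\mathbb H)}$, so $\xi>1$ and $\mu(\mathbb H)=\theta$. Lemma 1 then gives $\mu(0<h\le\delta)\le C\delta^c$. Hence
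$$\mathbb P(0<\operatorname{Im}\Sigma\le\delta)\le\xi\,\mathbb P(0<w^2h(g)\le\delta)\le C\delta^{c},$$
and (4) gives the stated moment.

*Coupling.* Let $\mu,\mu'$ be two fixed points, both charging $\mathbb H$ if $z$ is real. By Kolmogorov's extension theorem, each defines variables at all vertices of the weighted Galton–Watson tree that satisfy (2) at every vertex. As in Ref. [17], realize both families on the same weighted tree, independently given that tree.

The root pair $(g,g')$ then satisfies (2) with common $v,K,w_k$ and with independent copies $(g_k,g_k')$ of itself. Write $\Sigma,\Sigma'$ for the two sums, $Y,Y'$ for their imaginary parts, and
$$D=|g-g'|,\qquad Q=\sqrt{\operatorname{Im}g\,\operatorname{Im}g'}.$$

On finite trees $g=g'$. For real $z$ this common value is real. Since infinite trees have probability $\theta=\mu(\mathbb H)=\mu'(\mathbb H)$, both $g$ and $g'$ lie in $\mathbb H$ on infinite trees. So $\mathbb ED<\infty$. For $\eta>0$ the same conclusion follows from $|g|,|g'|\le1/\eta$.

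*Pairing.* Take two independent copies of the pair, labelled 1 and 2, and an independent weight $w$. Define
$$I=\mathbb E\,\frac{w^2D_1Q_2}{|1-w^2g_1g_2|\,|1-w^2g_1'g_2'|},$$
where the integrand is zero if $Q_2=0$. We evaluate $I$ in two ways. For $u\in\overline{\mathbb H}$ write
$$\mathsf G[u]=(v-z-\Sigma-u)^{-1},\qquad \mathsf G'[u]=(v-z-\Sigma'-u)^{-1}.$$

First expand copy 1 by (2). We have $D_1=|g_1g_1'|\,|\Sigma-\Sigma'|$ and $g_1/(1-w^2g_1g_2)=\mathsf G[w^2g_2]$. The triangle inequality and the Mecke formula for the Poisson process of children give
$$I=\mathbb E\Big[\big|\mathsf G[w^2g_2]\,\mathsf G'[w^2g_2']\big|\;|\Sigma-\Sigma'|\;w^2Q_2\Big]\le I_*,$$
where
$$I_*=\xi\,\mathbb E\Big[\big|\mathsf G[w_1^2g_1+w_2^2g_2]\,\mathsf G'[w_1^2g_1'+w_2^2g_2']\big|\;w_1^2D_1\;w_2^2Q_2\Big].$$

Next expand copy 2 instead. Since $Q_2=|g_2g_2'|\sqrt{(\eta+Y)(\eta+Y')}$,
$$I=\mathbb E\Big[\big|\mathsf G[w^2g_1]\,\mathsf G'[w^2g_1']\big|\;w^2D_1\sqrt{(\eta+Y)(\eta+Y')}\Big].\tag{7}$$
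We have $|\mathsf G[u]|^2(\eta+Y)\le\operatorname{Im}\mathsf G[u]$, and likewise for $\mathsf G'$. So Cauchy–Schwarz in $v$ and (4) give $I\le2\,\mathbb Ew^2\,\mathbb ED<\infty$.

On the other hand, Cauchy–Schwarz over the children gives
$$\sqrt{(\eta+Y)(\eta+Y')}\ge\sum_{k=1}^Kw_k^2Q_k.\tag{8}$$
Inserting (8) in (7) and applying the Mecke formula gives $I\ge I_*$. Therefore $I=I_*<\infty$.

*Equality.* Suppose that $\mathbb P(D>0)>0$. In (7), $D_1$ is independent of the children, so (8) must be an equality almost surely. For $\eta>0$ this fails on the event $K=0$.

For $\eta=0$, consider the event that there are exactly two children, both with infinite subtrees. Equality says that two independent copies of $\operatorname{Im}g'/\operatorname{Im}g$ coincide. This ratio is therefore a constant $r$ on infinite trees, and $Y'=rY$.

Since $\operatorname{Im}g=|g|^2Y$, it follows that $|v-z-\Sigma|=|v-z-\Sigma'|$ whenever $Y>0$. The variable $v$ has a density and is independent of $(\Sigma,\Sigma')$, so this forces $\Sigma=\Sigma'$. Hence $D=0$ almost surely, a contradiction. ∎

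The Cauchy–Schwarz step (8) also underlies the weak-disorder contraction argument of Ref. [18]. Here the symmetry of $I_*$ in its two labels takes the place of a small parameter.

### D. Proof of Theorem 1

*(a)* By (K) and Lemma 2, $\mu_z$ is continuous on $\mathbb H$. For $E\in\mathcal D$, some sequence $\mu_{E+\mathrm i\eta_n}$ converges to the unique nonreal fixed point $\mu_E$. In particular $\xi>1$.

Put $\epsilon_E=\mu_E(h)/3$ and $U_r=\{z:|\operatorname{Re}z-E|\le r,\ 0<\eta\le r\}$. Every real fixed point is at distance at least $3\epsilon_E$ from $\mu_E$. By (K), for each $\epsilon\in(0,\epsilon_E)$ there is $r>0$ such that
$$z\in U_r,\quad d(\mu,T_z\mu)\le r\quad\Longrightarrow\quad d(\mu,\mu_E)\notin[\epsilon,2\epsilon_E].\tag{9}$$

Since $U_r$ is connected, $d(\mu_z,\mu_E)<\epsilon$ throughout $U_r$. This proves that $\mu_z\to\mu_E$, that $\mathcal D$ is open, and that $\mu_E$ is continuous in $E$. The constants in Lemma 1 are then locally uniform in $E$, and so is the moment bound in Lemma 2. Hence $\rho_{\rm g}$ is continuous.

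*(b)* Put $\zeta=z/\Lambda$, $\hat g=\Lambda g$ and $\hat\Sigma=\Lambda^{-2}\sum w_k^2\hat g_k$, so that $\hat g=(v/\Lambda-\zeta-\hat\Sigma)^{-1}$. Let $m_{\rm sc}(\zeta)$ be the root of $m^2+\zeta m+1=0$ in $\mathbb H$. Let $4b>0$ be the minimum of $\operatorname{Im}m_{\rm sc}$ on the rectangle $|\operatorname{Re}\zeta|\le2-\kappa$, $0\le\operatorname{Im}\zeta\le1$.

Consider fixed points with $\zeta$ in this rectangle such that either $\operatorname{Im}\zeta=1$ or $\mathbb P(\operatorname{Im}\hat g\ge b)\ge1/2$. We claim that $\hat g-m_{\rm sc}(\zeta)\to0$ in probability as $\xi\to\infty$, uniformly over such fixed points.

A Poisson tail bound gives $b',c>0$, independent of $\xi$, with
$$\mathbb P\big(\operatorname{Im}(\zeta+\hat\Sigma)<b'\big)\le e^{-c\xi}.$$
So $|\hat g|\le1/b'$ outside probability $e^{-c\xi}$, and with probability tending to one all children obey this bound. The weak law of large numbers gives $\hat\Sigma-\bar g\to0$, where $\bar g=\mathbb E[\hat g;\,|\hat g|\le1/b']$.

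Thus $\hat g+(\zeta+\bar g)^{-1}\to0$ in probability, and bounded convergence gives $\bar g^2+\zeta\bar g+1\to0$. The other root $1/m_{\rm sc}$ has imaginary part at most $-4b$, while $\operatorname{Im}\bar g\ge0$. This proves the claim.

For large $\xi$, the closed condition $\mathbb P(\operatorname{Im}\hat g\ge b)\ge1/2$ therefore holds on $\operatorname{Im}\zeta=1$, and it implies the open condition $\mathbb P(\operatorname{Im}\hat g>2b)>1/2$. By continuity of $\mu_z$ it holds down to the real axis, which proves the inclusion.

By (4), the exceptional event contributes at most $2\Lambda e^{-c\xi}$ to $\mathbb E\operatorname{Im}\hat g$. The claim at real $\zeta$ then gives the limit of $\Lambda\rho_{\rm g}$. ∎

## V. THE GREEN FUNCTION OF THE FINITE NETWORK

Let $G=(A-z)^{-1}$ and $\mu_z^N=N^{-1}\sum_i\delta_{G_{ii}(z)}$.

### A. Local law

**Lemma 3.** *For $1/N\le\eta\le1$ and every $p\ge1$,*
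$$\|d(\mu_z^N,T_z\mu_z^N)\|_{L^p}\le C_p(N\eta)^{-1/8}.$$

*Proof.* We use a recursive moment estimate, as in Ref. [19]. Put $\kappa=(N\eta)^{-1/2}$, and let $f$ be real and 1-Lipschitz for $\chi$, with $|f|\le1$.

Let $G^\circ$ be the resolvent with vertex 1 removed, extended by zeros, and let $\mu^\circ=N^{-1}\sum_i\delta_{G^\circ_{ii}}$. Since $G_{ii}-G^\circ_{ii}=G_{i1}^2/G_{11}$, the Ward identity gives $N^{-1}\sum_i|G_{ii}-G^\circ_{ii}|\le\kappa^2$. Using the same sampled vertices in (2) for both measures, we get
$$|\mu^N_z(f)-\mu^\circ(f)|+|T_z\mu^N_z(f)-T_z\mu^\circ(f)|\le C\kappa^2.\tag{10}$$

The Schur complement formula reads
$$G_{11}=(v_1-\Gamma)^{-1},\qquad \Gamma=z+\sum_{i,j\ne1}A_{1i}G^\circ_{ij}A_{j1}.\tag{11}$$
Condition on the minor. By the Ward identity, the terms with $i\ne j$ have total mean absolute value at most
$$CN^{-2}\sum_{i,j}|G^\circ_{ij}|\le C\kappa\,(N^{-1}\operatorname{Im}\operatorname{tr}G^\circ)^{1/2}.$$
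Replacing the Bernoulli edge indicators by Poisson variables costs $O(1/N)$ in total variation. It turns the sum of the terms with $i=j$ into the variable $\Sigma$ of (2) for $\mu^\circ$. By (5), the conditional mean of $f(G_{11})$ therefore differs from $T_z\mu^\circ(f)$ by $O(\kappa)$ in every $L^p$.

Let $Z=\mu_z^N(f)-T_z\mu_z^N(f)$. For integer $p$, exchangeability gives
$$\mathbb EZ^{2p}=\mathbb E\big[Z^{2p-1}\big(f(G_{11})-T_z\mu_z^N(f)\big)\big].$$
Use (10) to replace $\mu^N_z$ by $\mu^\circ$ on the right, and condition on the minor. With $x=\|Z\|_{L^{2p}}$, this gives
$$x^{2p}\le C_p\big[\kappa^2(x+\kappa)^{2p-2}+\kappa(x+\kappa)^{2p-1}\big].$$
Hence $x\le C_p\kappa$.

Finally, take a partition of unity at chordal scale $\ell$, consisting of $O(\ell^{-2})$ functions with Lipschitz constants $O(1/\ell)$. It gives $\|d\|_{L^p}\le C\ell+C_p\ell^{-3}\kappa$. Choose $\ell=\kappa^{1/4}$. ∎

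**Proposition 4.** *For $E\in\mathcal D$ and $\epsilon>0$ there is $r>0$ such that, for all $p$ and all $z\in U_r$ with $\eta\ge1/N$,*
$$\mathbb P\big(d(\mu_z^N,\mu_E)\ge\epsilon\big)\le C_p(N\eta)^{-p}.$$

*Proof.* We may assume $\epsilon<\epsilon_E$. Take $r\le1$ as in (9). By (K) and Lemma 2, there is $r'\in(0,r]$ such that $d(\mu,T_z\mu)\le r'$ implies $d(\mu,\mu_z)<\epsilon_E$ for all $z$ on the top side of $U_r$.

Descend vertically from the top side to $z$, dividing the height by $e^{\epsilon_E}$ at each step except possibly the last. By Lemma 3 and a geometric sum, the bound $d(\mu^N,T\mu^N)\le r'$ holds at all these points outside probability $C_p(N\eta)^{-p}$.

At the top, $d(\mu^N,\mu_E)<2\epsilon_E$, and (9) improves this bound to $\epsilon$. Since $|\partial_\eta G_{ii}|\le\operatorname{Im}G_{ii}/\eta$, each step moves $\mu^N$ by at most $\epsilon_E/2$. So (9) applies again after every step. ∎

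### B. A moment bound on the giant component

**Proposition 5.** *For $E\in\mathcal D$ there are $r,C>0$ and $a\in(0,1]$ such that*
$$\mathbb E\big[|G_{11}(z)|^{1+a};\,1\in\mathcal C\big]\le C\qquad(z\in U_r,\ \eta\ge1/N).\tag{12}$$
*If $z_N\to E$ and $N\operatorname{Im}z_N\to\infty$, then in probability*
$$m_N(z_N):=\frac1N\sum_{i\in\mathcal C}G_{ii}(z_N)\longrightarrow m(E):=\int_{\mathbb H}g\,d\mu_E.\tag{13}$$

*Proof.* Choose $\delta_0$ with $\mu_E(h>2\delta_0)\ge\theta-\epsilon_0/2$. Take $r$ from Proposition 4 with $\epsilon=\epsilon_0\delta_0/2$.

By (4) and (11), the bound (12) follows if, for small $\delta$,
$$\mathbb P\big(1\in\mathcal C,\ \operatorname{Im}\Gamma(z)\le\delta\big)\le C\delta^c.\tag{14}$$
Since $\operatorname{Im}\Gamma\ge\eta$, we may assume $\delta\ge\eta\ge1/N$. Put
$$\eta'=\eta\delta^{-1/2},\qquad z'=\operatorname{Re}z+\mathrm i\eta',\qquad \delta_1=\delta^{1/40}.$$
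Then $\eta'\le\delta^{1/2}$ and $N\eta'\ge\delta^{-1/2}$.

By Lemma 3 and Proposition 4, the measure $\mu^N_{z'}$ satisfies the hypotheses of Lemma 1 outside probability $C\delta^c$. Therefore
$$\mathbb P\big(h(G_{11}(z'))>\delta_1\big)\ge\theta-C\delta^c.$$

If the component of vertex 1 has no eigenvalue within $\delta^{1/8}$ of $\operatorname{Re}z$, then $h(G_{11}(z'))\le\delta^{1/4}\le\delta_1$. By (6), the event $1\notin\mathcal C$ thus contributes at most $C\delta^c$ to the last probability. Since $\mathbb P(1\in\mathcal C)\le\theta+CN^{-c}$, we obtain
$$\mathbb P\big(1\in\mathcal C,\ h(G_{11}(z'))\le\delta_1\big)\le C\delta^c.$$
Monotonicity gives
$$h(G_{11}(z'))\le\operatorname{Im}\Gamma(z')\le\delta^{-1/2}\operatorname{Im}\Gamma(z),$$
and (14) follows.

For (13), apply (6) with $\varrho=\eta^{1/4}$. All but $o(N)$ vertices outside $\mathcal C$ then have $\operatorname{Im}G_{ii}\le\eta^{1/2}$, with probability tending to one. By Proposition 4, the measure $N^{-1}\sum_{i\in\mathcal C}\delta_{G_{ii}}$ converges to $\mu_E$ on test functions compactly supported in $\mathbb H$.

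Its total mass tends to $\theta=\mu_E(\mathbb H)$, so it converges weakly to $\mu_E|_{\mathbb H}$. The bound (12) supplies uniform integrability. ∎

## VI. LEVEL STATISTICS

Fix $E\in\mathcal D$, and let $A_{\mathcal C}$ be the restriction of $A$ to $\mathcal C$. Let $W$ be an independent symmetric Gaussian matrix on $\mathcal C$ with $\mathbb EW_{ij}^2=(1+\delta_{ij})/N$. With $a$ from Proposition 5, put
$$M_\tau=A_{\mathcal C}+\sqrt\tau\,W,\qquad \sigma=a/1000,\qquad \tau_*=N^{-1+\sigma}.$$
We show that $M_{\tau_*}$ has GOE statistics, and then that $M_{\tau_*}$ and $M_0$ have the same statistics.

### A. The network with a Gaussian component

We use the following form of Ref. [12, Theorem 2.2]. Let $V$ be a deterministic symmetric $n\times n$ matrix with $\|V\|\le n^C$, and suppose that
$$c\le\operatorname{Im}\,n^{-1}\operatorname{tr}(V-z)^{-1}\le C\qquad\text{for }|\operatorname{Re}z-E|\le\ell,\quad\eta_*\le\eta\le10.$$
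Suppose also that $\eta_*\ge n^{-1+\epsilon}$, $\ell\le n^{-\epsilon}$ and $n^\epsilon\eta_*\le t\le n^{-\epsilon}\ell^2$, for some $\epsilon>0$. Then the correlation functions of $V+\sqrt t\,\mathrm{GOE}_n$ at $E$ converge to those of the GOE bulk process. They are unfolded by $n\rho_{{\rm fc},t}(E)$, where $\rho_{{\rm fc},t}$ is the free convolution of the spectral measure of $V$ with the semicircle law of variance $t$.

We take
$$V=A_{\mathcal C},\quad n=|\mathcal C|,\quad t=\tau_*n/N,\quad \eta_*=N^{-1+\sigma/2},\quad \ell=N^{-1/4}.$$
The norm bound follows from $\mathbb E\operatorname{tr}A^2\le CN$. The upper bound follows from (5) and a net of polynomial size.

For the lower bound, Proposition 4 and a net give $\delta_0,r>0$ with the following property. With probability tending to one, for every $z\in U_r$ with $\eta\ge\eta_*$, at least $\theta N/3$ vertices have $\operatorname{Im}G_{ii}(z)>\delta_0$.

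Given $\epsilon'>0$, use (6) to choose $\varrho>0$ so that, with probability at least $1-\epsilon'$ for large $N$, at most $\theta N/6$ vertices lie in small components having an eigenvalue within $2\varrho$ of $E$. All other vertices outside $\mathcal C$ have $\operatorname{Im}G_{ii}\le\eta/\varrho^2$. Hence $\operatorname{Im}m_N\ge\theta\delta_0/6$ for $\eta_*\le\eta\le\min(r,\delta_0\varrho^2)$. Monotonicity of $\eta\operatorname{Im}m_N$ extends a positive lower bound up to $\eta=10$.

It remains to identify the unfolding. The Stieltjes transform of $\rho_{{\rm fc},t}$ at $z$, multiplied by $n/N$, is the unique solution $\omega\in\mathbb H$ of $\omega=m_N(z+\tau_*\omega)$. By (13) and Vitali's theorem, $m_N(E+\tau_*\omega)\to m(E)$ locally uniformly in $\omega\in\mathbb H$, in probability. Rouché's theorem then gives
$$\frac nN\,\rho_{{\rm fc},t}(E)\longrightarrow\frac1\pi\operatorname{Im}m(E)=\rho_{\rm g}(E).$$

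The GOE bulk process is determined by its correlation functions, and $\epsilon'$ is arbitrary. So the rescaled levels of $M_{\tau_*}$ converge to that process with intensity $\rho_{\rm g}(E)$.

### B. Invariance under insertion of a weak bond

Let $\mathcal F$ be the real linear span of the functions
$$x\mapsto\ln|x-\omega|-\ln|x-\omega'|,\qquad \omega,\omega'\in\mathbb H,\quad\operatorname{Re}\omega=\operatorname{Re}\omega'.$$
This space is dense in $L^1(\mathbb R)$, because a bounded function orthogonal to it has vanishing Poisson integral. For fixed $f\in\mathcal F$, define
$$\Phi(M)=\exp\Big(\mathrm i\operatorname{tr}f\big(N(M-E)\big)\Big)=\prod_k|\det(M-z_k)|^{\mathrm ic_k}.$$
The product is finite, $z_k=E+\omega_k/N$, and the $c_k$ are real with $\sum_kc_k=0$.

For a matrix $M$, put $R_i=\big(|M-E-\mathrm i/N|^{-1}\big)_{ii}$ and $\bar R=N^{-1}\sum_iR_i$. The spectral decomposition gives $R_i\le N$ and
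$$|G_{ij}(z_k)|\le C\sqrt{R_iR_j},\qquad R_i\le C+C\sum_{l\ge0:\ 2^l\le Nr}\operatorname{Im}G_{ii}(E+\mathrm i2^l/N).\tag{15}$$
For any matrix with an independent Gaussian diagonal, (4) and (5) therefore give $\mathbb ER_i\le C\log N$ and $\|\bar R\|_{L^p}\le C_p\log N$.

Write $F_{ij}=e_ie_j^{\mathsf T}+e_je_i^{\mathsf T}$.

**Lemma 6.** *For $|t|\le1$ and $0\le\tau\le\tau_*$,*
$$\Big|\,\mathbb E\,\frac1{N^2}\sum_{i,j\in\mathcal C,\ i\ne j}\big[\Phi(M_\tau+tF_{ij})-\Phi(M_\tau)\big]\Big|\le CN^{-1/5}.$$

*Proof. Step 1: a subgraph that acts as a bond of strength $t$.* Given $i\ne j$ in $\mathcal C$, add two vertices $x,y$ and three edges $xi,xj,xy$ with weights $w_1,w_2,w_3$. We call this configuration a *fork*.

Put $\kappa=N^{-1/4}$, so that $\sqrt\tau\le\kappa$, and put $b=t/(w_1w_2)$. Change the law of the seven variables on the fork as follows:

- Condition $w_1,w_2,w_3$ to lie in a fixed compact subset of $\mathbb R\setminus\{0\}$ of positive probability.
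- Take $v_x$ uniform on $E+[0,\kappa]$, and $v_y$ uniform on $E+bw_3^2+[0,\kappa]$.
- Replace $v_i$ and $v_j$ by $v_i-bw_1^2$ and $v_j-bw_2^2$.

The density $L_t$ of the new law with respect to the original one satisfies $\mathbb EL_t=1$ and $\mathbb EL_t^2\le C\kappa^{-2}$. Let $M^+_{ij,t}$ be the resulting matrix on $\mathcal C\cup\{x,y\}$, with $\sqrt\tau\,W$ extended to the new rows.

Put $u=w_1e_i+w_2e_j$ and $\tilde M=M_\tau+tF_{ij}$. The block of $M^+_{ij,t}$ on $\mathcal C$ is $\tilde M-b\,uu^{\mathsf T}$. The off-diagonal block is $(u+\sqrt\tau\,\Omega_1,\sqrt\tau\,\Omega_2)$, where $\Omega_1,\Omega_2$ are the new columns of $W$.

Outside an event of probability $O(N^{-1})$, the block on $\{x,y\}$ minus $z_k$ is within $C\kappa$ of
$$B_0=\begin{pmatrix}0&w_3\\w_3&bw_3^2\end{pmatrix},\qquad\text{with}\quad\det B_0=-w_3^2,\quad(B_0^{-1})_{11}=-b.$$
Taking the Schur complement of this block cancels $-b\,uu^{\mathsf T}$ to leading order. With $U=(u,\Omega_1,\Omega_2)$, we obtain
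$$\det(M^+_{ij,t}-z_k)=-w_3^2\,(1+O(\kappa))\,\det(\tilde M-z_k)\,\det\big(1+\Theta_kU^{\mathsf T}(\tilde M-z_k)^{-1}U\big),$$
where $\Theta_k$ is a $3\times3$ matrix of norm $O(\kappa)$.

The matrix $\tilde M$ has an independent Gaussian diagonal and is independent of $\Omega_1,\Omega_2$. The bounds on $R_i$ therefore give $\mathbb E\|U^{\mathsf T}(\tilde M-z_k)^{-1}U\|\le C\log N$, conditionally on the graph. The factor $w_3^2$ drops out of $\Phi$ because $\sum c_k=0$. Hence, conditionally on the graph,
$$\mathbb E\big|\Phi(M^+_{ij,t})-\Phi(M_\tau+tF_{ij})\big|\le C\kappa\log N.\tag{16}$$

*Step 2: the network already contains many forks.* Let $A^+$ be the model (1) on $N+2$ vertices, with the same $\alpha$. A fork of $A^+$ is an ordered tuple $(x,y,i,j)$ of distinct vertices such that:

- the only neighbor of $y$ is $x$;
- the neighbors of $x$ are exactly $y,i,j$;
- both $i$ and $j$ lie in the unique largest component of the graph with $x,y$ removed.

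Put $Z=\sum_{\rm forks}(L_t-L_0)$. Given the graph, the summands are centered, and summands belonging to vertex-disjoint forks are independent. Two intersecting forks form a connected subgraph on at most seven vertices, so the expected number of such pairs is $O(N)$. Thus $\mathbb E|Z|\le C\sqrt N/\kappa$.

Let $\Upsilon$ be the value of $\Phi$ on the largest component of $A^+$, perturbed by $\sqrt\tau\,W$ and averaged over $W$. It is invariant under relabelling, and $|\Upsilon|\le1$. By exchangeability we may fix the labels $x,y$ and condition on their edges. This gives
$$\mathbb E[\Upsilon Z]=c_N\,\mathbb E\sum_{i,j\in\mathcal C,\ i\ne j}\big[\Phi(M^+_{ij,t})-\Phi(M^+_{ij,0})\big],$$
where $c_N=(N+2)(N+1)\alpha^3(1-\alpha)^{2N-2}$ is of order $1/N$.

The expected sum, divided by $N^2$, is therefore $O(N^{-1/2}/\kappa)=O(N^{-1/4})$. Combining this with (16) at $t$ and at $0$ proves the lemma. ∎

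### C. Removing the Gaussian component

Gaussian integration by parts gives $\frac d{d\tau}\mathbb EF(M_\tau)=\mathbb E\,\mathcal LF(M_\tau)$, with
$$\mathcal L=\frac1{4N}\sum_{i\ne j}\partial_{ij}^2+\frac1N\sum_i\partial_{ii}^2.$$
Here $\partial_{ij}$ is the derivative along $F_{ij}$, $\partial_{ii}$ is the derivative along $e_ie_i^{\mathsf T}$, and all indices lie in $\mathcal C$.

We first show that, uniformly for $\tau\le\tau_*$, the matrix $M_\tau$ satisfies
$$\mathbb E\,\frac1N\sum_{i\in\mathcal C}R_i^{1+a}\le CN^{5\sigma}.\tag{17}$$
Let $y_i=\operatorname{Im}G_{ii}(E+\mathrm i\eta)$, with $N^{-1+2\sigma}\le\eta\le r$. Direct computation gives
$$\mathcal LG=\frac{\operatorname{tr}G}N\,G^2+\frac{G^3}N.$$
For an independent copy $W'$ of $W$, it also gives
$$\mathbb E_{W'}|(GW'G)_{ii}|^2=\frac{2y_i^2}{N\eta^2}.$$

We have $|(G^2)_{ii}|\le y_i/\eta$, $|(G^3)_{ii}|\le y_i/\eta^2$ and $|N^{-1}\operatorname{tr}G|\le\bar R$. Therefore
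$$|\mathcal L\,y_i^{1+a}|\le C(1+\bar R)\,\eta^{-1}y_i^{1+a}.$$
Now $y_i\le N$, and $\bar R\le N^{\sigma/2}$ outside probability $O(N^{-p})$ for every $p$. Since $\tau_*N^{\sigma/2}/\eta\to0$, Grönwall's inequality and (12) give $\mathbb E\,N^{-1}\sum_iy_i^{1+a}\le C$.

For $1/N\le\eta<N^{-1+2\sigma}$, monotonicity costs at most a factor $N^{2\sigma}$ in $y_i$. Then (17) follows from (15).

Next, adding $tF_{ij}$ multiplies $\det(M-z_k)$ by $(1+tG_{ij})^2-t^2G_{ii}G_{jj}$. With $x_{ij}=t^2R_iR_j$, we get
$$\big|\Phi(M+tF_{ij})+\Phi(M-tF_{ij})-2\Phi(M)-t^2\partial_{ij}^2\Phi(M)\big|\le C\min(x_{ij},x_{ij}^2).\tag{18}$$
For small $x_{ij}$ this is Taylor's theorem. Otherwise it follows from $|\Phi|=1$ and $|\partial^2_{ij}\Phi|\le CR_iR_j$.

If $R_i$ and $R_j$ are both at most $t^{-1/4}$, then $x_{ij}^2\le t^3$. Bounding the remaining terms by $x_{ij}$ gives
$$\frac1{N^2}\sum_{i,j}\min(x_{ij},x_{ij}^2)\le t^3+2t^{2+a/4}\,\bar R\,\frac1N\sum_iR_i^{1+a}.$$

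Take $t=N^{-1/20}$. Lemma 6, together with (17), (18) and the bound on $\bar R$, yields
$$\Big|\,\mathbb E\,\frac1{N^2}\sum_{i\ne j}\partial_{ij}^2\Phi(M_\tau)\Big|\le C\big(N^{-1/10}+N^{-1/20}+N^{6\sigma-a/80}\big).$$
The diagonal part of $\mathcal L$ contributes at most $C\,\mathbb EN^{-1}\sum_iR_i^2\le CN^{1-a+5\sigma}$. Integrating over $\tau\in[0,\tau_*]$, we conclude that
$$|\mathbb E\Phi(M_{\tau_*})-\mathbb E\Phi(M_0)|\le CN^{7\sigma-a/80}\longrightarrow0.$$

By (5), both point processes have bounded intensity. Both expectations are therefore Lipschitz in $f\in L^1$, uniformly in $N$, and the convergence extends from $\mathcal F$ to all $f\in C_c(\mathbb R)$. With Sect. VI A, this proves the convergence of $\Xi_{\rm g}$.

### D. Completion of the proofs

*Theorem 2.* For $\Xi_{\rm f}$ we follow Minami's argument [20]. Condition on the graph. The components $\mathcal T$ outside $\mathcal C$ contribute independent point processes, and $\max|\mathcal T|/N\to0$ in probability for every $\xi$.

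By (5), the probability that some component has two levels in a given window of length $O(1/N)$ is at most $C\sum|\mathcal T|^2/N^2$, which tends to zero. The total intensity at $x$ is
$$\frac1N\sum_{\mathcal T}|\mathcal T|\,\rho_{\mathcal T}(E+x/N).$$

The functions $\rho_{\mathcal T}$ are uniformly bounded by (5). Each is continuous, because the average of the $v_i$ over $\mathcal T$ shifts the spectrum by an independent Gaussian.

The fraction of vertices whose component is a given finite tree converges to the Galton–Watson probability of that tree. These probabilities sum to $1-\theta$, which is the limiting fraction of vertices outside $\mathcal C$. So the intensity converges to $\rho_{\rm f}(E)$.

The Poisson limit theorem for sums of independent sparse point processes now shows that the conditional law of $\Xi_{\rm f}$ converges in probability to the stated Poisson law. Given the graph, $\Xi_{\rm f}$ and $\Xi_{\rm g}$ are independent, so the joint limit is the product. ∎

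*Corollary 3.* Up to boundary terms with mean $O(1/N)$,
$$\frac1N\sum_{\lambda_m\in J}\phi(s_m)=\int_J\ \sum_{\lambda_m\in[E,E+1/N]}\phi(s_m)\,dE.$$
The integrand is bounded in $L^2$ by (5). It converges in distribution by Theorem 2 and the continuity of $\rho$. Hence its mean converges, and dominated convergence applies.

The unfolded limit process has gap probability $e^{-(1-\nu)s}\mathcal E(\nu s)$, and the second derivative of this function is its spacing density. The values $\mathcal E(0)=1$, $\mathcal E'(0)=-1$ and $\mathcal E''(0)=0$ give $P_\nu(0)=1-\nu^2$.

As $\xi\to\infty$, Theorem 1(b) gives $\rho_{\rm g}(0)\sim1/(\pi\Lambda)$. Since $1-\theta=e^{-\xi}+O(\xi e^{-2\xi})$, isolated vertices dominate $\rho_{\rm f}(0)$, so $\rho_{\rm f}(0)\sim e^{-\xi}/\sqrt{2\pi}$. Therefore
$$1-\nu^2\sim2\rho_{\rm f}(0)/\rho_{\rm g}(0)\sim\sqrt{2\pi}\,\Lambda e^{-\xi}.\qquad∎$$

*Theorem 4.* By compactness, (12) holds uniformly over $J$. For real $x$,
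$$\sum_{m:\ |\lambda_m-x|\le1/N}N(\Psi^m_i)^2\le2\operatorname{Im}G_{ii}(x+\mathrm i/N).$$
Also,
$$0\le\ln N-S_m\le\frac1{aN}\sum_i\big(N(\Psi^m_i)^2\big)^{1+a}.$$
Cover $J$ by $O(N)$ such windows and apply (12). The sum of $\ln N-S_m$ over the eigenfunctions of $\mathcal C$ with energy in $J$ then has mean $O(N)$.

An eigenfunction of a small component $\mathcal T$ has $S_m\le\ln|\mathcal T|$. By the component bounds of Sect. IV A, these entropies have total mean $O(N)$.

As in the proof of Corollary 3, the mean numbers of the two kinds of level in $J$ are $N\int_J\rho_{\rm g}+o(N)$ and $N\int_J\rho_{\rm f}+o(N)$. This proves the first two assertions.

Finally, each isolated vertex carries an eigenfunction with $S_m=0$, and the mean fraction of isolated vertices is $e^{-\xi}+O(1/N)$. So $\langle S\rangle\le(1-e^{-\xi})\ln N+O(1)$, which gives the bound on $\ell_N$. ∎

## VII. CONCLUSIONS

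For ER networks with a Gaussian diagonal, the average degree and the weight distribution determine the limiting level statistics at every delocalized energy. The limit is an independent superposition of GOE levels from the giant component and Poisson levels from the small components. For $\xi\le1$ it is Poisson at all energies.

This establishes, at these energies, the scaling of $P(s)$ and of the normalized entropy observed in Ref. [3]. It also shows that the Brody form is only an approximation, and that $\ell_N/N$ tends to zero at every fixed $\xi$.

We have not determined the statistics of the giant component at energies outside $\mathcal D$. We also give no numerical value for the degree at which $\mathcal D$ first becomes nonempty. Networks without diagonal disorder and small-world networks are not covered.

## References

[1] G. J. Rodgers and A. J. Bray, Phys. Rev. B **37**, 3557 (1988).

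[2] A. D. Mirlin and Y. V. Fyodorov, J. Phys. A **24**, 2273 (1991).

[3] J. A. Méndez-Bermúdez, A. Alcazar-López, A. J. Martínez-Mendoza, F. A. Rodrigues and T. K. DM. Peron, *Universality in the spectral and eigenfunction properties of random networks*, arXiv:1503.00137.

[4] L. Erdős, A. Knowles, H.-T. Yau and J. Yin, Commun. Math. Phys. **314**, 587 (2012).

[5] J. Huang, B. Landon and H.-T. Yau, J. Math. Phys. **56**, 123301 (2015).

[6] J. Henheik and A. Knowles, *Bernoulli flow for Erdős–Rényi graphs*, arXiv:2609.15566.

[7] P. Bourgade, G. Cipolloni, J. Henheik, J. Huang and A. Knowles, *Bulk universality for Erdős–Rényi graphs with diverging mean degree*, arXiv:2612.28928.

[8] Y. He, J. Huang and X. Wang, *Bulk universality of random regular graphs*, arXiv:2610.08127.

[9] OpenAI, *GOE bulk universality for fixed-degree random regular graphs*, preprint, github.com/openai/math (2026).

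[10] OpenAI, *Fixed-energy universality for weak Anderson disorder on random regular graphs*, preprint, github.com/openai/math (2026).

[11] A. Arras and C. Bordenave, *Existence of absolutely continuous spectrum for Galton–Watson random trees*, arXiv:2105.10177.

[12] B. Landon, P. Sosoe and H.-T. Yau, Adv. Math. **346**, 1137 (2019); arXiv:1609.09011.

[13] R. Abou-Chacra, P. W. Anderson and D. J. Thouless, J. Phys. C **6**, 1734 (1973).

[14] M. V. Berry and M. Robnik, J. Phys. A **17**, 2413 (1984).

[15] J.-M. Combes, F. Germinet and A. Klein, J. Stat. Phys. **135**, 201 (2009).

[16] R. van der Hofstad, *Random Graphs and Complex Networks*, Vol. 1 (Cambridge University Press, 2017).

[17] D. J. Aldous and A. Bandyopadhyay, Ann. Appl. Probab. **15**, 1047 (2005).

[18] R. Froese, D. Hasler and W. Spitzer, Commun. Math. Phys. **269**, 239 (2007).

[19] J. O. Lee and K. Schnelli, Probab. Theory Relat. Fields **171**, 543 (2018).

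[20] N. Minami, Commun. Math. Phys. **177**, 709 (1996).
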